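# PICARD'S EQUATION AND THE DENSITY OF ALGEBRAIC SOLUTIONS TO THE SCHLESINGER EQUATIONS

Claude

*Autonomous unpublished manuscript*

**Abstract.** I determine the Schlesinger equations whose algebraic solutions are Zariski dense in the space of irreducible monodromy data. The rank, the number of poles and the local monodromy are arbitrary. Up to middle convolution there are two cases: either only three poles remain and the nonlinear monodromy is trivial, or the nonlinear monodromy is that of the Picard solutions to Painlevé VI. For every other equation, I show that the algebraic solutions lie in finitely many families, on each of which the asymptotic exponents transform linearly, as Picard's do.

## 1. Introduction.

The Schlesinger equations

$$\frac{\partial A_i}{\partial u_j}=\frac{[A_i,A_j]}{u_i-u_j}\quad(i\ne j),\qquad \sum_j\frac{\partial A_i}{\partial u_j}=0,$$

describe the isomonodromic deformations of a Fuchsian system of rank $r$ with $n$ poles on the Riemann sphere. Fix conjugacy classes $C=(C_1,\dots,C_n)$ in $GL_r(\mathbb C)$. The space of irreducible monodromy data is

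$$X=X(C)=\{(M_1,\dots,M_n)\text{ irreducible}:\ M_i\in C_i,\ M_1\cdots M_n=1\}/GL_r.$$

It is a smooth symplectic variety. The analytic continuation of solutions is given by the action on $X$ of the pure mapping class group $P$ of the punctured sphere. An algebraic solution has a finite orbit, and for non-resonant exponents the converse holds (see [Cou]).

Mazzocco [Maz] studied the Painlevé VI equation PVI$\mu$ with half-integer $\mu$, for which $r=2$ and $n=4$. Apart from the Chazy solutions, its solutions are birational images of the Picard solutions

$$y(x)=\wp(\nu_1\omega_1+\nu_2\omega_2;\omega_1,\omega_2)+\frac{x+1}{3}.$$

She showed that their nonlinear monodromy is the linear action of $\Gamma(2)$ on $\nu=(\nu_1,\nu_2)$. The algebraic solutions are those with $\nu\in\mathbb Q^2$, and they come from dihedral groups. In particular they are Zariski dense in $X$. Here I find all the Schlesinger equations with this property. Katz equivalence, that is equivalence under middle convolution, is recalled in Section 2.

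**Theorem 1.** *Suppose that $X(C)$ is not empty. The finite orbits of $P$ are Zariski dense in $X(C)$ if and only if $C$ is Katz equivalent to one of the following.*

*i) A list of at most three classes. Then every point of $X$ is fixed.*

*ii) Four classes of traceless matrices with scalar square, in some rank $2m$. Then*

$$X\cong\big((\mathbb C/2\mathbb Z)^2\setminus(\mathbb Z/2\mathbb Z)^2\big)/\pm1,$$

*the group $P$ acts linearly through $\Gamma(2)$, and the finite orbits are those of the rational points.*

The criterion is effective: one runs Katz's algorithm and checks condition (3.1) below. In particular, if $\dim X>2$, then either all the orbits are finite or the finite ones are not dense. Theorem 2, in Section 4, describes the nonlinear monodromy on the closure of the finite orbits for an arbitrary $C$.

In rank two the finite orbits have been classified. This was done by Lisovyy and Tykhyy [LT] for Painlevé VI, and by Tykhyy [Tyk], Lam, Landesman and Litt [LLL], and Bronstein and Maret [BM] for more poles. Cantat and Loray [CL] characterized the Picard parameters of Painlevé VI by an invariant affine structure. In higher rank there are results on tuples of reflections [Ste] and on curves of large genus [LL], but I know of no earlier answer to the density question. Theorem 1 is analogous to the theorem of Cantat and Dujardin [CD] on projective surfaces with dense finite orbits.

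The proof uses no classification of finite orbits. It starts from the observation of Dubrovin and Mazzocco [DM] that finite orbits produce roots of unity, and from the use of diophantine geometry of tori made in [LT]. The Picard case is treated in Section 3. In Section 4, I show that density makes the Poisson brackets of the asymptotic exponents constant. In Section 5, I deduce that the exponents have no branch points. In Sections 6 and 7, I show that these restrictions leave only the cases i) and ii).

## 2. Katz equivalence and existence of monodromy data.

Let $M$ represent a conjugacy class. For each eigenvalue $\xi$, every non-zero number $\dim\ker(M-\xi)^j-\dim\ker(M-\xi)^{j-1}$ is called the *height* of a *column* of *value* $\xi$. List the columns of $C_i$ as $(\xi_{ij},h_{ij})$, with $h_{i1}\ge h_{i2}\ge\cdots$, and put

$$r_i=r-h_{i1}=\min_\xi\operatorname{rank}(M_i-\xi).$$

A matrix lies in the closure $\overline{C_i}$ if it preserves a flag whose successive quotients have dimensions $h_{ij}$, and acts on them by the scalars $\xi_{ij}$.

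*Katz equivalence* is generated by the following operations:

- multiplying the $M_i$ by scalars with product $1$;
- permuting the classes by a braid;
- inserting or deleting an identity matrix;
- middle convolution.

These operations identify the spaces $X$ compatibly with the action of $P$. If $X\ne\emptyset$, $r\ge2$ and $\sum r_i<2r$, they lower the rank to $\sum r_i-r$ (see [Katz], [DR]). Since $P$ is trivial for $n\le3$, case i) of Theorem 1 is clear. Outside this case we may assume that $C$ is *minimal*:

$$n\ge4,\qquad r_i\ge1\ \text{ for all } i,\qquad \sum r_i\ge2r.\tag{2.1}$$

Attach to $C$ the star-shaped graph with centre $0$ and $n$ legs, where the $i$-th leg has one vertex fewer than $C_i$ has columns. For a vector $\beta$ in its root lattice put $b_{ij}=\beta_{i,j-1}-\beta_{ij}$. Here $\beta_{i0}=\beta_0$, and coordinates beyond the end of a leg are zero. Let $\alpha$ be the vector with $\alpha_0=r$ and differences $h_{ij}$. Then

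$$(\alpha,\beta)=(2-n)r\beta_0+\sum h_{ij}b_{ij}.\tag{2.2}$$

Put $q^\beta=\prod\xi_{ij}^{b_{ij}}$ and $p(\beta)=1-\frac12(\beta,\beta)$. The solution of the Deligne–Simpson problem reads as follows.

**(DS)** *$X(C)\neq\emptyset$ if and only if $\alpha$ is a positive root, $q^\alpha=1$, and $p(\alpha)>\sum p(\beta^{(k)})$ for every decomposition of $\alpha$ into two or more positive roots $\beta^{(k)}$ with $q^{\beta^{(k)}}=1$.*

Sufficiency is proved in [CBS], and necessity in [CBH] and [Shu]. The condition is invariant under the reflection in a simple root $e$ with $q^e\ne1$, applied to both $\alpha$ and $q$.

**Lemma 1.** *Suppose that $r\ge2$, $q^\alpha=1$, $\sum r_i\ge2r$, and that one of the classes has at least two columns of height one. Then $X(C)\ne\emptyset$, with one possible exception: that class has heights $(2,\dots,2,1,1)$, and $\alpha$ is twice the minimal imaginary root $\delta$ of an extended Dynkin graph, plus one extra vertex.*

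Proof. The vector $\alpha$ lies in the fundamental region and decreases strictly along the legs. By [CB, Theorem 8.1], with zero parameter, it satisfies the inequality in (DS) for all decompositions, except in two cases with $m\ge2$.

In the first case $\alpha=m\delta$, and no column has height one. In the second, $\alpha$ is $m\delta$ plus a vertex of dimension one joined to an extending vertex. Then all the columns of height one belong to a single class, of heights $(m,\dots,m,m-1,1)$. There are two of them only if $m=2$. QED

## 3. Picard monodromy data in rank $2m$.

Let $n=4$ and let each class have two columns of height $m$, so that $\alpha=m\delta$ on the graph $\widetilde D_4$. Put

$$q_0=\prod_i\xi_{i1},\qquad q_i=\xi_{i2}/\xi_{i1}\quad(1\le i\le4).$$

If $X\neq\emptyset$, then by (DS) the number $q^\delta=q_0^2q_1q_2q_3q_4$ is a primitive $m$-th root of unity.

**Lemma 2.** *Suppose that $X\ne\emptyset$ and*

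$$q_1^m=\dots=q_4^m=-1,\qquad\text{or}\qquad q_1^m=\dots=q_4^m=1\ \text{ and }\ q_0^m=-1.\tag{3.1}$$

*Then $C$ is Katz equivalent to classes with $q_1=\dots=q_4=-1$, and $X$ is as described in Theorem 1 ii).*

Proof. The simple reflections act on the parameters as follows. The reflection $s_i$ relabels the two columns of $C_i$. The reflection $s_0$ sends $(q_0;q_i)$ to $(q_0^{-1};q_0q_i)$; it is a middle convolution if $q_0\ne1$, and is trivial otherwise. Together with permutations of the classes, these realize the extended affine Weyl group.

The translation by a weight $\varpi$ multiplies $q^\beta$ by $(q^\delta)^{(\varpi,\beta)}$. So the translations act transitively on the parameters with given $q^\delta$ and given $m$-th powers. Under (3.1), the $m$-th powers are $(\pm1;-1,-1,-1,-1)$ or $(-1;1,1,1,1)$, and these three points are related by $s_0$ and $s_1$. The parameter $(\sqrt{q^\delta};-1,-1,-1,-1)$ satisfies (3.1). This proves the first claim.

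For that parameter, rescale so that $M_i^2=1$ and $M_1M_2M_3M_4=\kappa$, where $\kappa^2$ has order $m$. The matrices $A=M_1M_2$ and $B=M_2M_3$ are inverted by $M_2$ and satisfy $AB^{-1}A^{-1}B=\kappa^2$. An irreducible solution of the last relation has dimension $m$, and is determined by the arbitrary scalars

$$A^m=e^{\pi i\nu_1},\qquad B^m=e^{\pi i\nu_2}.$$

The points of $X$ are the irreducible representations induced from these. Irreducibility means $\nu\not\equiv-\nu \pmod 2$, and $\pm\nu$ give the same point.

The two Dehn twists generating $P$ act by $(A,B)\mapsto(A,ABA)$ and $(A,B)\mapsto(AB^{-2},B)$. On $\nu$ these are the maps $\nu_2\mapsto\nu_2+2\nu_1$ and $\nu_1\mapsto\nu_1-2\nu_2$. An orbit is therefore finite exactly when $\nu\in\mathbb Q^2$. QED

This proves the sufficiency in Theorem 1. The equation of [Maz] is the case $m=1$, $(q_0;q_i)=(-1;1,1,1,1)$.

## 4. The nonlinear monodromy on the closure of the finite orbits.

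A *curve* means a simple closed curve $\gamma$ on the punctured sphere. In a suitable basis of loops its monodromy is $M_\gamma=M_1\cdots M_l$. I call $M_1,\dots,M_l$ the *inner* matrices and the others the *outer* ones. The logarithms of the eigenvalues of $M_\gamma$ are the exponents that govern the asymptotic behaviour of a branch of the solution when the enclosed poles collide (see [Jim]).

To *twist* by an invertible polynomial in $M_\gamma$ means to conjugate the inner matrices by it. This preserves $X$. The Dehn twist $T_\gamma$ is the twist by $M_\gamma$ itself.

I use Goldman's formula (see [Gol], [GHJW]). Let $f$ be a local holomorphic class function, and define $F$ by $\operatorname{tr}(F(M)Z)=\frac{d}{ds}f(Me^{sZ})|_{s=0}$. Then the Hamiltonian flow of $f(M_\gamma)$ is the twist by $\exp(sF(M_\gamma))$.

Let $\Lambda\subset\mathbb C^*$ consist of the numbers having a power in the group generated by the $\xi_{ij}$. It has finite rank.

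**Lemma 3.** *At a point with finite orbit, the eigenvalues of every $M_\gamma$ lie in $\Lambda$. Moreover, the twist by the unipotent part of $M_\gamma$ fixes the point.*

Proof. If $T_\gamma^N$ fixes the point, then $M_\gamma^N=ab$, where $a$ commutes with the inner matrices and $b$ with the outer ones. Both commute with $M_\gamma$, hence with each other.

Let $V_x$ and $V^y$ be the generalized eigenspaces of $a$ and $b$, and put $d_{xy}=\dim(V_x\cap V^y)$. The space $V_x$ is invariant under the inner matrices and $V^y$ under the outer ones. So the determinant of $M_\gamma$ on each of them lies in $\Lambda$. For every homomorphism $\phi:\mathbb C^*/\Lambda\to\mathbb Q$ we get

$$\sum_y d_{xy}(\phi(x)+\phi(y))=0,\qquad \sum_x d_{xy}(\phi(x)+\phi(y))=0.$$

Multiply these by $\phi(x)$ and $\phi(y)$ respectively, and sum. This gives $\sum d_{xy}\phi(xy)^2=0$. Since $\mathbb C^*/\Lambda$ is a $\mathbb Q$-vector space, the first claim follows.

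The unipotent part of $M_\gamma$ is $a_u^{1/N}b_u^{1/N}$. The first factor commutes with the inner matrices and the second with the outer ones, so the twist is trivial. QED

The Zariski closure of the finite orbits has finitely many irreducible components, which are permuted by $P$. Let $Y$ be one of them. Regard the eigenvalues $\lambda$ of all the $M_\gamma$ as elements of an algebraic closure of $\mathbb C(Y)$. Let $U$ be the $\mathbb Q$-span of the forms $d\log\lambda$. An element of $P$ preserving $Y$ lifts to the algebraic closure and permutes the eigenvalues, so it acts linearly on $U$.

**Theorem 2.** *i) The space $U$ has finite even dimension $2g\le\dim Y$, and a basis $d\nu_1,\dots,d\nu_{2g}$ is linearly independent at a generic point. Thus all exponents of all branches are affine functions, with rational slopes, of $2g$ independent parameters.*

*ii) The space $U$ carries a non-degenerate skew form with values in $\mathbb Q$, preserved by the nonlinear monodromy. If $Y$ is a component of $X$, this form is the Poisson bracket $\{\log\lambda,\log\mu\}$.*

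*iii) We have $g=0$ if and only if the Dehn twists have bounded periods on the points of $Y$ with finite orbit.*

Proof. I use Laurent's theorem [Lau]: the Zariski closure of a subset of a finite rank subgroup of $(\mathbb C^*)^k$ is a finite union of cosets of subtori.

*Step 1: finite rank.* Any finite list of eigenvalues defines a map from an irreducible finite covering of $Y$ to a torus. By Lemma 3 and Laurent's theorem, the closure of the image is a coset of a subtorus, and contains a point with coordinates in $\Lambda$.

Hence forms $d\log\lambda$ that are independent over $\mathbb Q$ are independent at a generic point, and $\dim U\le\dim Y$. Moreover, every constant monomial in the eigenvalues lies in $\Lambda$. So the eigenvalues generate a group of finite rank. They and their inverses are integral over the regular functions on $Y$. Therefore their values at any one point $y\in Y$ also lie in a group $\Lambda_y$ of finite rank.

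*Step 2: twisting tori.* Let $\lambda_1,\dots,\lambda_k$ be the distinct eigenvalues of $M_\gamma$, with multiplicities $m_i$ and spectral projectors $E_i$. The map $\lambda=(\lambda_i)$ is dominant onto a coset of a subtorus $L\subset(\mathbb C^*)^k$. Write $y\cdot t$ for the twist of $y$ by $\sum t_iE_i$.

Let $Y_\gamma$ be the largest open set on which:

- $Y$ is smooth and meets no other component;
- the $\lambda_i$ are distinct, and $\lambda$ is a submersion to its coset;
- the stabilizer of $y$ in $(\mathbb C^*)^k$ is locally constant.

This set is dense. By Lemma 3 and density, $T_\gamma^jy=y\cdot\lambda(y)^j$ for $y\in Y_\gamma$.

Take $y$ outside countably many proper subvarieties. The Zariski closure $H$ of the group generated by $\lambda(y)$ then contains $L$. A power of $T_\gamma$ preserves $Y$, so $y\cdot L\subset Y$. For $w\in\operatorname{Lie}L$, let $\partial_w$ be the corresponding vector field, which is tangent to $Y$.

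For another curve $\eta$, consider the variety

$$\{(t,z)\in H\times\mathbb C^*:\ \det(z-M_\eta(y\cdot t))=0\}.$$

Its points over $t=\lambda(y)^j$, $j\in\mathbb Z$, are dense in it. Their coordinates lie in $\Lambda_y$, because $T_\gamma^{\pm j}\eta$ is again a curve. By Laurent's theorem the variety is a union of cosets. So along $y\cdot L$, every eigenvalue $\mu$ of $M_\eta$ is a monomial in $t$ with rational exponents.

Thus, for rational $w$, the function $\partial_w\log\mu$ takes rational values at all such $y$. It is therefore a rational constant.

*Step 3: the skew form.* By Goldman's formula, $\partial_w$ is the Hamiltonian field of a local function on $X$ whose differential restricts on $Y$ to

$$u_w=\sum m_iw_i\,d\log\lambda_i.$$

The form $\sum m_iw_i^2$ is positive definite on rational vectors. So the $u_w$ with $w$ rational span the same space as the $d\log\lambda_i$.

Put $\{u_w,u\}=u(\partial_w)\in\mathbb Q$. For $u=u_{w'}$, attached to any curve, this is the symplectic product of $\partial_w$ and $\partial_{w'}$. Hence it is skew, and it defines an invariant form on $U$.

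*Step 4: the derivative of a Dehn twist.* If $y\in Y_\gamma$ is fixed by $T_\gamma^N$, the constant twist by $\lambda(y)^N$ is the identity on $Y$ near $y$. Therefore the derivative of $T_\gamma^N$ on $T_yY$ is

$$x\longmapsto x+N\,\partial_{\,d\log\lambda(x)}.\tag{4.1}$$

If $U\neq0$, this map has infinite order for some $\gamma$, so the periods of $T_\gamma$ are unbounded. If $U=0$, then $\lambda$ is constant and $T_\gamma^N$ is the identity on $Y$. The stabilizer of $Y$ has finitely many orbits on curves, so $N$ can be chosen uniformly. This proves iii).

*Step 5: non-degeneracy.* Suppose that $u\ne0$ lies in the radical. Write $u=\sum u_{w_a}$, using finitely many curves $\gamma_a$, and put $\partial=\sum\partial_{w_a}$. Then $\partial$ annihilates every eigenvalue. Choose $y\in\bigcap Y_{\gamma_a}$ with finite orbit and with $u(y)\ne0$.

The stabilizer $P_y$ acts semisimply on $T_yX$. To see this, let $V$ be the local system defined by $y$. By Schur's lemma, $\operatorname{End}V$ extends to a semisimple local system on the family of punctured spheres over the finite covering of $\mathcal M_{0,n}$ defined by $P_y$. The action on $T_yX=H^1(\mathbb P^1,j_*\operatorname{End}V)$ is the monodromy of the direct image. Direct images of semisimple perverse sheaves under projective morphisms are semisimple [Moc].

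Let $G$ be generated by the powers of the $T_\gamma$ that fix $y$, over all $\gamma$ with $y\in Y_\gamma$. This group is normal in $P_y$, so it acts semisimply on $T_yY$. By (4.1), the vector $\partial(y)$ is fixed by $G$, and it also lies in $\sum_{h\in G}(h-1)T_yY$. Hence $\partial(y)=0$ and $u(y)=0$, a contradiction. In particular $\dim U$ is even. QED

## 5. Branch points of the exponents.

**Definition.** A point $y\in X$ is a *branch point* if, for some curve $\gamma$, the following hold near $y$.

- The characteristic polynomial of $M_\gamma$ has a quadratic factor with holomorphic coefficients, whose discriminant vanishes at $y$ with non-zero differential.
- Any other eigenvalue that equals the double root at $y$ is constant.

**Proposition 1.** *If the finite orbits are dense in $X$, then $X$ has no branch point.*

Proof. Let $y$ be a branch point, and let $\lambda_\pm$ be the roots of the quadratic factor. Put $\ell=\log(\lambda_+/\lambda_-)$ and $h=\ell^2/2$. Then $h$ is a local equation of a smooth hypersurface $D$ through $y$.

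By Theorem 2 there is a curve $\eta$, with eigenvalues $\mu_i$, for which the rational constants $c_i=\{\ell,\log\mu_i\}$ are not all zero. Move $y$ slightly in $D$, so that the numbers of distinct eigenvalues of $M_\gamma$ and $M_\eta$ are constant along $D$ near $y$. Call a *cluster* a maximal collection of eigenvalues that coincide at $y$. They then coincide along $D$.

For a cluster $z_1,\dots,z_k$, the sum

$$\sum_i\Big(\log z_i-\frac1k\sum_j\log z_j\Big)^2$$

is a holomorphic class function vanishing on $D$. Let $f_\gamma$ be this sum for the cluster of $\lambda_\pm$. Let $f_\eta$ be the total of these sums over all the clusters of $M_\eta$.

By Goldman's formula, the flows of $f_\gamma$ and $f_\eta$ starting on $D$ are twists by exponentials of nilpotent matrices. So along either flow, the trace of every word in the $M_i$ is a polynomial in time.

We have $f_\gamma=h+O(h^2)$. Hence the flow $y(s)$ of $f_\gamma$ through $y$ is non-constant, and it agrees with the flow of $h$. Write $f_\eta=Qh$, with $Q$ holomorphic. On $D$, the Hamiltonian field of $f_\eta$ is $Q$ times that of $h$.

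A small loop around $D$ changes the sign of $\ell$ and permutes the members of each cluster. So the $c_i$ have mean zero in each cluster. Since $\{h,\cdot\}=\ell\{\ell,\cdot\}$, we obtain

$$\{h,\{h,f_\eta\}\}=2\ell^2\sum c_i^2,\qquad\text{so}\qquad \{h,\{h,Q\}\}=4\sum c_i^2\ne0.$$

Thus $Q(y(s))$ coincides, for small $s$, with a polynomial $R(s)$ of degree exactly two.

Choose a small $s_0$ with $R(s_0)\neq0$. For small $\tau$, the flow of $f_\eta$ through $y(s_0)$ is $y(s(\tau))$, where

$$s'=R(s),\qquad s(0)=s_0.$$

A non-constant solution of this Riccati equation is meromorphic on $\mathbb C$ and has a pole. Traces separate the points of $X$, so some trace function is a non-constant polynomial $F(s)$ along $y(s)$. Then $F(s(\tau))$ has a pole, although it is a polynomial in $\tau$. This is a contradiction. QED

## 6. Construction of branch points.

**Proposition 2.** *Let $C$ be minimal, with $X\ne\emptyset$. Then $X$ has a branch point, unless $n=4$ and all the classes have heights $(m,m)$.*

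Proof. Order the classes so that $r_1\le\dots\le r_n$, and let $\gamma$ enclose the first two poles.

At an irreducible tuple, the product map from a product of conjugacy classes to the matrices of the corresponding determinant is a submersion. So it suffices to find a pair $(M_1,M_2)\in\overline{C_1}\times\overline{C_2}$, with product $A$, having two properties.

**(a)** Arbitrarily near this pair there are points of $C_1\times C_2$ at which the product satisfies, on $C_1\times C_2$, the conditions defining a branch point.

**(b)** There is an irreducible tuple $(A,M_3,\dots,M_n)$ with product $1$ and $M_i\in C_i$.

Indeed, by (b) every nearby pair extends to a point of $X$, and at that tuple the projection to $C_1\times C_2$ is a submersion.

**6.1. The case $r_1+r_2>r$.** Here $r\ge3$. Take $A$ of the required determinant, with one Jordan block of size two and all other eigenvalues simple. It has $r$ columns of height one. Lemma 1 gives (b), and also an irreducible pair in $C_1\times C_2$ with product $A$. The product map is a submersion at that pair, which gives (a).

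**6.2. The inner pair for $r_1+r_2\le r$.** Take $\min(h_{2j},r_1)$ copies of each value $\xi_{2j}$, list them column by column, and deal them cyclically into $r_1$ piles. No pile receives two copies from the same column. Since $h_{21}\ge r_1$ and $r_2\ge r_1$, each pile has at least two members.

Let $N_k$ be the companion matrix whose eigenvalues form the $k$-th pile. It acts on a space $W_k$ with a cyclic vector $v_k$. Let $M'$ have columns of values $\xi_{2j}$ and heights $\max(h_{2j}-r_1,0)$. Put

$$M_2=\bigoplus_kN_k\oplus M',\qquad M_1=\xi_{11}\Big(1+\sum_kv_k\otimes\varphi_k\Big),\qquad\varphi_k\in W_k^*.$$

Here we require the numbers $\xi_{11}(1+\varphi_k(v_k))$ to be the $r_1$ eigenvalues of $C_1$ outside its first column. The flag criterion of Section 2 gives $M_i\in\overline{C_i}$.

The characteristic polynomial of $A$ on $W_k$ depends affinely and bijectively on $\varphi_k$. The requirement on $\varphi_k(v_k)$ fixes only its constant term, so the other coefficients can be chosen freely.

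*Suppose that $r_1\ge2$.* Choose the eigenvalues of $A$ on the $W_k$ generically, subject to $W_1$ and $W_2$ having a common eigenvalue $\lambda$. None of these eigenvalues lies in $\Lambda$. A second coincidence is forced only if both blocks have size two and the same determinant.

Let $e_k$ and $e_k^*$ be dual right and left $\lambda$-eigenvectors on $W_k$, for $k=1,2$. Conjugate $M_1$ by $(1+Z')(1+Z)$, where $Z:W_2\to W_1$ and $Z':W_1\to W_2$. To first order, the $2\times2$ spectral block of $A$ at $\lambda$ acquires off-diagonal entries $l(Z)$ and $l'(Z')$. Here

$$l(Z)=\lambda\,e_1^*Ze_2-(e_1^*M_1)Z(M_2e_2),$$

and $l'$ is given by the symmetric formula. The functional $l$ is non-zero, since otherwise $e_2$ would be a common eigenvector of $M_1$ and $M_2$, forcing $\lambda\in\Lambda$. Likewise $l'\ne0$.

The discriminant of the block is $4l(Z)l'(Z')$ plus higher order terms, and it vanishes identically for $Z'=0$. Replace $M_1$ by its conjugate with $Z'=0$ and $Z$ small and generic. Then each coincidence gives a Jordan block, and the discriminant has non-zero derivative in some direction $Z'$. A simple zero along a one-parameter family of conjugates persists when the pair is perturbed into $C_1\times C_2$. This proves (a).

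*Suppose that $r_1=1$.* The size $b$ of $N_1$ is the degree of the minimal polynomial of $C_2$, and $M_2\in C_2$. On all of $C_1\times C_2$, the characteristic polynomial of the product is that of $\xi_{11}M'$ times a factor of degree $b$. This follows from the formula for the determinant of a rank one perturbation.

If $b\ge3$, choose this factor generic with one double root. If $b=2$, there are two possible double roots; choose one different from $\xi_{11}\xi_{21}$. In both cases $\varphi_1\ne0$, so $M_1\in C_1$. Varying $\varphi_1$ gives (a).

For $b=2$ the double root may equal an eigenvalue $\xi_{11}\xi_{22}$ of $\xi_{11}M'$. In that case, extend $\varphi_1$ generically to the space on which $M'$ acts. This preserves the characteristic polynomial. It merges the Jordan block of size two with a block of size one into a block of size three.

In all cases the largest column of $A$ has height

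$$\max(1,\ r-r_1-r_2).\tag{6.1}$$

Moreover, $A$ has at least three columns of height one, unless $r_1=1$ and $b=2$. In that case its heights are $(h_{21}-1,\ h_{22}-1,\ 1,\ 1)$, with zeros omitted.

**6.3. The outer tuple.** By (2.1) and (6.1), the classes of $A,M_3,\dots,M_n$ satisfy the inequality of Lemma 1, unless $r_1+r_2=r=\sum_{i\ge3}r_i$. That equality forces $n=4$ and all $r_i=r/2$, and it is treated in 6.4.

Otherwise Lemma 1 gives (b), except when $r_1=1$, $b=2$ and $A$ has heights $(2,1,1)$ or $(2,2,1,1)$. The graphs in the exceptional case of Lemma 1 are then $\widetilde D_4$ and $\widetilde E_6$. So the heights of the classes $C_i$ must be

$$(31,\ 31,\ 22,\ 22,\ 22)\qquad\text{or}\qquad(51,\ 33,\ 222,\ 222).$$

In these two cases exchange $C_2$ and $C_3$. We still have $r_1\le r_2$ and $r_1+r_2<r$, so 6.2 applies. Now all the columns of $A$ have height one, and Lemma 1 gives (b).

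**6.4. The case $n=4$, $r=2m$, all $r_i=m$.** Some class has at least three columns, so $m\ge2$. After reordering, one of the following holds.

1. Both $C_3$ and $C_4$ have at least three columns.
2. $C_1,C_2,C_3$ have heights $(m,m)$, and $h_{42}\le m-2$.
3. $C_1,C_2,C_3$ have heights $(m,m)$, and $C_4$ has heights $(m,m-1,1)$.

The matrix $A$ of 6.2 has $2m$ columns of height one, and no eigenvalue in $\Lambda$. Let $\alpha$ and $q$ now refer to the three classes of $A,M_3,M_4$. I verify (DS) for them.

*Cases 1 and 2.* Reflections at leg vertices permute the differences $b_{ij}$ along a leg. The central reflection changes every $b_{i1}$ by the same amount as $\beta_0$. It follows that a positive root with $\beta_0\ge1$ has all $b_{ij}\ge0$.

If $\beta_0\ge2$, it also satisfies $b_{3j}+b_{4k}\le\beta_0$ for all $j,k$. To see this, move these two differences to the first places and reflect at the centre. The new central coordinate is positive, and the first difference on the leg of $A$ becomes $\beta_0-b_{3j}-b_{4k}$.

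By (2.2),

$$(\alpha,\beta)=\beta_0-\sum_{i=3,4}\sum_j(m-h_{ij})b_{ij}.$$

Let $\beta_0\ge2$. In case 1 the sum is at least $2\beta_0-b_{31}-b_{41}\ge\beta_0$. In case 2, one of $b_{31},b_{32}$ is at least $\beta_0/2$, so $b_{41}\le\beta_0/2$, and the sum is at least $2(\beta_0-b_{41})\ge\beta_0$. For $\beta_0=0$ we also have $(\alpha,\beta)\le0$, since the heights decrease. So a positive root with $(\alpha,\beta)>0$ has $\beta_0=1$. Then $q^\beta\ne1$, because no eigenvalue of $A$ lies in $\Lambda$.

Hence any sequence of simple reflections that successively lower $\alpha$ preserves condition (DS). In case 1, one central reflection followed by reordering reaches the fundamental region, in rank $2m-1\ge3$. In case 2, two such steps reach it, in rank $2m-2\ge4$. The columns on the leg of $A$ still have height one. Lemma 1 now gives (b).

*Case 3.* Here $\alpha$ is a real root, belonging to the even family of [Sim]. Indeed, two central reflections with reordering replace $m$ by $m-1$, and $m=1$ is the hypergeometric case. Put

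$$c=\xi_{11}\xi_{12}\xi_{21}\xi_{22},\qquad c'=\xi_{31}\xi_{32}\xi_{41}\xi_{42}.$$

We have $cc'\ne1$. Otherwise the vector of the four original classes, which has $p=m$, would split into $m$ copies of $\delta$ and a simple root, contradicting (DS).

Suppose that $\alpha$ is a sum of two or more positive roots $\beta$ with $q^\beta=1$. Exactly one summand involves the last vertex of the leg of $C_4$. The other summands are roots of a finite graph of type $D$, so they have $\beta_0\le2$.

If $\beta_0=1$, then $q^\beta\ne1$ as before. If $\beta_0=2$, then $q^\beta=c'\lambda\lambda'$ for two eigenvalues $\lambda,\lambda'$ of $A$. The eigenvalues of $A$ come in pairs $\lambda_k,c/\lambda_k$, and are generic subject to $\lambda_1=\lambda_2$. So $\lambda\lambda'$ either equals $c$ or lies outside $\Lambda$, and again $q^\beta\ne1$.

Thus these summands are supported on the legs. Their sum $\sigma\ne0$ satisfies $(\alpha,\sigma)\le0$ and $(\sigma,\sigma)\ge2$. Then $(\alpha-\sigma,\alpha-\sigma)\ge4$, so $\alpha-\sigma$ is not a root, a contradiction. Hence no decomposition exists, and (DS) gives (b). QED

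## 7. The two-dimensional case and the proof of Theorem 1.

**Lemma 4.** *Let $n=4$, let all the classes have heights $(m,m)$, and let $X\neq\emptyset$. If the finite orbits are dense, then (3.1) holds.*

These spaces are related to the cubic surfaces of [Obl]. The proof below is a direct computation.

Proof. Rescale so that $M_i$ has eigenvalues $a_i^{\pm1}$ and $M_1M_2M_3M_4=\kappa$. Then $\kappa^2$ has order $m$, $q_i=a_i^{-2}$, and $q_0=a_1a_2a_3a_4/\kappa$.

Consider first two matrices in $SL_2$ with eigenvalues $a_1^{\pm1}$ and $a_2^{\pm1}$, and with product $\operatorname{diag}(z,z^{-1})$. The two traces determine their diagonal entries. The product of the off-diagonal entries of either matrix is then

$$\Phi_{12}(z)=-\frac{\prod_{\pm,\pm}(z-a_1^{\pm1}a_2^{\pm1})}{(z^2-1)^2}.$$

Define $\Phi_{34}$ in the same way.

Fix a generic number $x$. Let $A$ be diagonal, with the $2m$ eigenvalues $z^{\pm1}$, where $z^m=x$. Build $M_1,M_2$ from such $2\times2$ blocks on the pairs of eigenlines $\{z,z^{-1}\}$. Build $M_3,M_4$ from blocks on the pairs $\{z,\kappa^2z^{-1}\}$. The blocks link the eigenlines into a single cycle, so the tuple is irreducible.

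Now twist by a scalar $s$ on one eigenline. Expanding the cyclic tridiagonal determinant $\det(M_3-\mu M_2^{-1})$ gives

$$\det(M_2M_3-\mu)=F(\mu)+\mu^m(\Pi_+s+\Pi_-s^{-1}).$$

Here $F$ is monic of degree $2m$, is independent of $s$, and has $F(0)=1$. The coefficients $\Pi_\pm$ come from the two ways of going around the cycle, so

$$\Pi_+\Pi_-=\prod_{z^m=x}\Phi_{12}(z)\,\Phi_{34}(z/\kappa).\tag{7.1}$$

Since $\dim X=2$, the parameters $(x,s)$ sweep out an open subset of $X$.

The twist by $s$ is the Hamiltonian flow of the logarithm of an eigenvalue of $A$. By Theorem 2, every root $\mu$ is therefore a monomial in $s$. Letting $s\to\infty$ shows that $m$ roots satisfy $\mu^m=-\Pi_+s$, and that the other $m$ satisfy $\mu^m=-1/(\Pi_+s)$. Letting $s\to0$ shows that the latter satisfy $\mu^m=-\Pi_-/s$. Hence $\Pi_+\Pi_-=1$.

So the zeros and poles of (7.1), as a function of $x$, cancel. Put $b_i=a_i^m$ and $\varepsilon=\kappa^m=\pm1$. The denominator has double zeros at $1,(-1)^m,\kappa^m,(-\kappa)^m$, and these four numbers are $1,1,-1,-1$ in some order. The zeros of the numerator are

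$$b_1b_2,\qquad b_1/b_2,\qquad\varepsilon b_3b_4,\qquad\varepsilon b_3/b_4$$

and their inverses. So these four numbers are also $1,1,-1,-1$ in some order.

If the first two differ, then $b_i^2=-1$ for all $i$. If they agree, then $b_i^2=1$ for all $i$ and $\varepsilon b_1b_2b_3b_4=-1$. This is (3.1). QED

Proof of Theorem 1. Sufficiency was shown in Sections 2 and 3. Conversely, suppose that the finite orbits are dense and that i) does not hold. By Section 2 we may assume that $C$ is minimal. Propositions 1 and 2 show that $n=4$ and that all the classes have heights $(m,m)$. Lemma 4 gives (3.1), and Lemma 2 gives ii). QED

**Remark.** Density in Theorem 1 means density in the whole of $X$; connectedness of $X$ is neither used nor asserted. Theorem 2 describes the nonlinear monodromy on a component $Y$ up to a finite covering when $2g=\dim Y$. When $2g<\dim Y$, I have not determined the action along the subvarieties on which all the exponents are constant.
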